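# Strong consistency of BIC for Gaussian mixtures with unknown means, covariances and order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study penalized likelihood estimation of the number of components of a multivariate Gaussian mixture in which each component has its own mean and covariance matrix. We prove that the Bayesian information criterion (BIC) is strongly consistent with no bound on the means, no upper bound on the covariances and no bound on the order. Only a lower bound on the variances is imposed, without which the likelihood is infinite, and this bound may tend to zero. When orders up to $n^{o(1)}$ are compared, we find the exact polynomial rate of decay at which BIC breaks down. Finally, for location mixtures with bounded means, we show that the minimal strongly consistent penalty is $\log\log n$ per component, with constant one.

## 1 Introduction

A standard way to choose the number of clusters in a data set is to fit Gaussian mixtures of increasing order and compare them by the criterion of Schwarz (1978); see Fraley and Raftery (2002). The usual justification of BIC rests on a quadratic expansion of the likelihood, which fails as soon as a mixture has too many components. Consistency has therefore been proved case by case. To our knowledge it has remained open for the model most often fitted, in which all means and covariance matrices are free. This paper settles that case.

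Let $\phi_{\mu,\Sigma}$ be the Gaussian density on $\mathbb R^d$. For $\sigma>0$ put
$$
\mathcal F_q(\sigma)=\Big\{\sum_{i=1}^q w_i\phi_{\mu_i,\Sigma_i}:\ w_i\ge0,\ \sum_i w_i=1,\ \mu_i\in\mathbb R^d,\ \Sigma_i\succeq\sigma^2I\Big\}.
$$
We call $\sigma$ the *floor*. We observe i.i.d. $X_1,X_2,\dots$ with density $f_0$ and write $\ell_n(f)=\sum_{i\le n}\log f(X_i)$. Given floors $\sigma_n$, penalties $\varpi_n>0$ and maximal orders $q_n\le\infty$, define
$$
\hat\ell_{n,q}=\sup_{f\in\mathcal F_q(\sigma_n)}\ell_n(f),\qquad
\hat q_n=\min\ \operatorname*{arg\,max}_{1\le q\le q_n}\ \{\hat\ell_{n,q}-q\varpi_n\}.
$$
Each component contributes $D=(d+1)(d+2)/2$ parameters, so BIC corresponds to $\varpi_n=\frac D2\log n$. The *order* $q_0$ of a Gaussian mixture $f_0$ is the least number of components that represents it. The estimator is *strongly consistent* if, almost surely, $\hat q_n=q_0$ for all large $n$.

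Leroux (1992) showed that criteria of this kind do not underestimate the order. Overestimation is harder to exclude. Keribin (2000) did so for a compact parameter set and a known bound on the order, under a linear independence condition on the first two derivatives of the kernel; see also Gassiat (2002). Gassiat and van Handel (2013, 2014) removed the bound on the order for location mixtures. They cover unbounded Gaussian means through a sieve of slowly growing radius. Conditions of second-order identifiability also underlie the recent limit theorems of Le et al. (2026). Such conditions fail for Gaussian components with free covariances, because a second derivative in the mean is a multiple of a first derivative in the covariance (Ho and Nguyen, 2016; Kasahara and Shimotsu, 2015).

Entropy and coding arguments need no identifiability, but they bound the log-likelihood ratio only by a multiple of $q\log n$. They have led to consistency or oracle results for penalties heavier than BIC, or for penalties with unspecified constants (Chambaz et al., 2009; Maugis and Michel, 2011; Nguyen and Nguyen, 2025). We show that for a fixed floor the ratio is at most a multiple of $q\log\log n$, simultaneously for all $q$. This order cannot be improved, as is already visible with two components (Hartigan, 1985; Liu and Shao, 2004).

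One of our theorems uses a result of Zhang and Volgushev (2026), who study the nonparametric maximum likelihood estimator in bounded location mixtures. They expand $f-f_0$ in moment differences and show that finitely many moments control all the others. Hence the set of *normalized* differences does not become more complex as $f$ approaches $f_0$. In their model, this result leads us to the exact minimal penalty (Section 3). With free covariances the moment comparison is no longer available, since a Gaussian density is itself a mixture of narrower Gaussians. We reach the same scale-free control by keeping local moments up to order $O(\log n)$ and using that they are polynomials in only $O(q)$ parameters.

## 2 Order selection in Gaussian mixture models

We write $R_n(f)=\ell_n(f)-\ell_n(f_0)$ for the log-likelihood ratio. The Hellinger distance is given by $h^2(f,g)=1-\int\sqrt{fg}$, and $h(f)=h(f,f_0)$. Besides $D$, the results involve the constant
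$$
\kappa=\lfloor (d+1)^2/4\rfloor .
$$
Our standing assumption is the following.

**(GM)** The density $f_0$ is a Gaussian mixture of order $q_0$. For all large $n$ we have $n^{-2}\le\sigma_n\le1$, $f_0\in\mathcal F_{q_0}(\sigma_n)$ and $q_0<q_n\le\infty$.

If $\sigma_n\to0$ and $q_n\to\infty$, the conditions involving $f_0$ hold for every finite Gaussian mixture.

**Theorem 2.1.** *Assume (GM).*

1. *There is a constant $K_d$, depending only on $d$, such that $\hat q_n$ is strongly consistent whenever*
$$
\varpi_n=o(n),\qquad \varpi_n/\log\log n\to\infty,\qquad \varpi_n\ge K_d\log(1/\sigma_n).
$$
*In particular, BIC with $q_n=\infty$ is strongly consistent whenever $\sigma_n\ge n^{-D/(2K_d)}$.*

2. *Let $\varpi_n$ be the BIC penalty, let $\sigma_n=n^{-c}$ with $0<c\le2$, and let $\log q_n=o(\log n)$. Put*
$$
c_d=\frac{D}{2\kappa}=1+\frac1{2\lceil d/2\rceil}.
$$
*If $c<c_d$, then $\hat q_n$ is strongly consistent. If $c>c_d$, then almost surely $\hat q_n>q_0$ for all large $n$.*

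**Remark 2.1 (Choice of the floor).** With $\sigma_n=1/\log n$ and $q_n=\infty$, BIC recovers the order of every finite Gaussian mixture without any prior information. Under the mild restriction on $q_n$ in part 2, the floor $1/n$ is admissible in every dimension. By contrast, when the order is known, the univariate maximum likelihood estimator tolerates floors as small as $\exp(-n^a)$ with $a<1$ (Tanaka and Takemura, 2006).

**Remark 2.2 (Submodels and local maxima).** For $q\ne q_0$, the proof of part 1 uses only upper bounds on the likelihood. It therefore applies to any submodels of $\mathcal F_q(\sigma_n)$ whose $q_0$-th member contains $f_0$, such as common, diagonal or known covariances. For known covariances this removes the sieve of Gassiat and van Handel (2013). For the same reason, the fits with $q\ne q_0$ may be arbitrary local maxima.

### 2.1 A general lemma for the likelihood ratio

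The first ingredient is not specific to mixtures. Let $f_0$ be any probability density with respect to a measure $\nu$. A family $\mathcal F$ of probability densities is of *type $(p,\Delta,M)$* if there are $\psi_1,\dots,\psi_M\in L_1(\nu)$ and polynomials $\pi_1,\dots,\pi_M$ on $\mathbb R^p$, of degree at most $\Delta\ge1$, such that each $f\in\mathcal F$ equals $\sum_a\pi_a(\vartheta)\psi_a$ for some $\vartheta\in\mathbb R^p$.

**Lemma 2.1.** *Let $\mathcal F$ be of type $(p,\Delta,M)$ with $p\ge2$. Let $0<\varepsilon\le1/4$, $N\ge2$ and $t>0$. There is an absolute constant $C_0$ such that, outside an event of probability at most*
$$
(C_0\Delta M^2/\varepsilon)^p\,(\log N)\,e^{-t},
$$
*we have*
$$
R_n(f)+\frac\varepsilon5\,Nh^2(f)\le(1+2\varepsilon)t+1\qquad\text{for all }f\in\mathcal F\text{ and }N/2\le n\le N.
$$

The lemma requires no identifiability, no envelope and no finite chi-square divergence. Inequalities of this shape go back to Wong and Shen (1995). Two features matter here: the complexity term is $p\log(\Delta M)$ rather than $p\log N$, and the coefficient of $t$ is close to one.

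The proof combines concavity with two known tools. One is a basis of nearly maximal determinant, as in Auerbach's lemma and the barycentric spanners of Awerbuch and Kleinberg (2008). The other is the count of sign patterns of Warren (1968), familiar in learning theory from Goldberg and Jerrum (1995).

### 2.2 A key lemma on local moments

The second ingredient reduces Gaussian mixtures to families of the above type.

**Lemma 2.2.** *There is $C=C(d)$ such that the following holds for all large $N$. Let $L=\log N$ and $\mathcal X=\{x:|x|\le L\}$. There are an integer $\Delta\le CL$ and, for each $\sigma\in[N^{-2},1]$, a collection $\mathcal E(\sigma)$ of at most $L^C\sigma^{-\kappa}$ Borel subsets of $\mathcal X$ with this property. For every Gaussian density $e^Q$ with covariance $\Sigma\succeq\sigma^2I$, some $E\in\mathcal E(\sigma)$ satisfies*
$$
\sup_{x\in\mathcal X}\Big|e^{Q(x)}-\mathbf 1_E(x)\sum_{k=0}^\Delta\frac{Q(x)^k}{k!}\Big|\le N^{-3}.
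$$

Summing over the components assigned to one set $E$ gives a polynomial in $x$ on $E$. Its coefficients are linear combinations of moments, of order at most $\Delta$, of the corresponding part of the mixing distribution in the natural parametrization. These are the local moments. Doss et al. (2023) also use moments to bound local entropy, for location mixtures of fixed order.

Together the two lemmas give our main inequality, which does not require $f_0$ to be a mixture.

**Proposition 2.1.** *Suppose $\int e^{a|x|^2}f_0(x)\,dx<\infty$ for some $a>0$, and let $0<\varepsilon\le1/4$. There is $C=C(d,\varepsilon)$ such that the following holds almost surely for all large $n$. For all $\sigma\in[n^{-2},1]$, all $q\ge1$, all $0\le j\le q$, and all $f\in\mathcal F_q(\sigma)$ with at least $j$ components satisfying $\Sigma_i\succeq(\log n)^{-2}I$,*
$$
R_n(f)+\frac\varepsilon5\,nh^2(f)\le(1+2\varepsilon)\,\kappa\,(q-j)\log\frac1\sigma+Cq\log\big(\min\{q,1/\sigma\}\log n\big).\tag{1}
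$$

### 2.3 Statistical consequences

#### 2.3.1 Growth of the likelihood ratio

The leading constant in (1) is exact.

**Theorem 2.2.** *Assume (GM), and fix $q\ge q_0$ and $0<\varepsilon\le1/4$. Almost surely,*
$$
\kappa(q-q_0)\log\frac1{\sigma_n}-O(\log\log n)\ \le\ \hat\ell_{n,q}-\ell_n(f_0)\ \le\ (1+2\varepsilon)\kappa(q-q_0)\log\frac1{\sigma_n}+O(\log\log n).
$$

The constant has a geometric meaning. A superfluous component can collapse onto the affine hull of $u$ outlying observations and gain $(d+1-u)\log(1/\sigma_n)$ at each of them. The maximum of $u(d+1-u)$ is $\kappa$.

#### 2.3.2 Density estimation

**Corollary 2.1.** *Let $f_0$ be as in Proposition 2.1. Almost surely, the following hold for all large $n$.*

1. *For fixed $\sigma\le1$, every $q$ and every $f\in\mathcal F_q(\sigma)$ with $\ell_n(f)\ge\ell_n(f_0)$ satisfy $h^2(f)\le C(d)\,q\log\log n/n$.*

2. *Let $\sigma_n\le1$ with $\log(1/\sigma_n)=o(\log n)$, and let $\varpi_n$ be the BIC penalty. If $(\hat q,\hat f)$ maximizes $\ell_n(f)-q\varpi_n$ over $q\ge1$ and $f\in\mathcal F_q(\sigma_n)$ to within one, then*
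$$
nh^2(\hat f)\le20+20\inf_{q\ge1}\ \inf_{f\in\mathcal F_q(\sigma_n)}\{\ell_n(f_0)-\ell_n(f)+q\varpi_n\}.
$$

Part 1 improves the rate $\log n/n$ that Ho and Nguyen (2016) obtain on compact parameter sets. Part 2 is an oracle inequality for BIC with its own constant, and it allows the model to be misspecified.

## 3 The minimal penalty

For location mixtures with bounded means, Gassiat and van Handel (2013) proved that $\varpi_n/\log\log n\to\infty$ with $\varpi_n=o(n)$ gives strong consistency, and that a small multiple of $\log\log n$ does not. We identify the critical multiple in the Gaussian case. It is the one found by Hannan and Quinn (1979) for autoregressions.

**(LOC)** All components have covariance $I$ and means in a compact set $\Theta\subset\mathbb R^d$, and $\hat\ell_{n,q}$ is the supremum over this submodel. The density $f_0$ belongs to the submodel, has order $q_0$, and has its means in the interior of $\Theta$.

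**Theorem 3.1.** *Let $q_n=\infty$.*

1. *Under (LOC), almost surely*
$$
\limsup_{n\to\infty}\frac{\hat\ell_{n,q_0+1}-\hat\ell_{n,q_0}}{\log\log n}
=\limsup_{n\to\infty}\ \sup_{q>q_0}\frac{\hat\ell_{n,q}-\hat\ell_{n,q_0}}{\log\log n}=1 .
$$
*The penalty $\varpi_n=c\log\log n$ is strongly consistent if $c>1$. If $c<1$, then almost surely $\hat q_n>q_0$ infinitely often.*

2. *Under (GM), with a fixed floor $\sigma$ and all true covariances $\succ\sigma^2I$, the first limit superior lies in $[1,\infty)$ almost surely. In particular, $\varpi_n=c\log\log n$ is not strongly consistent for $c<1$.*

**Remark 3.1 (Why the constant is universal).** The threshold in part 1 does not depend on $d$, $\Theta$ or $f_0$. The reason is the theorem of Zhang and Volgushev (2026) that the normalized scores of *all* mixing distributions on $\Theta$ form one Donsker class. A single law of the iterated logarithm then controls every order at once.

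## 4 Summary and discussion

BIC is strongly consistent for the order of a multivariate Gaussian mixture with free means and covariances. With a fixed floor, the minimal penalty is of order $\log\log n$. With a vanishing floor, each superfluous component gains about $\kappa\log(1/\sigma_n)$, and comparing this gain with the penalty gives the threshold $c_d$.

Three points remain open. We have not decided the boundary cases $c=c_d$ in Theorem 2.1 and $c=1$ in Theorem 3.1. The exact threshold $c_d$ is proved only for $q_n=n^{o(1)}$; for $q_n=\infty$ we prove consistency for a smaller, unspecified exponent. Finally, we have not determined the constant in front of $\log\log n$ when the means are unrestricted.

## 5 Supplement

Constants $C$ may change from line to line.

### 5.1 Proof of Proposition 2.1

Fix a large $N=2^l$, and use the notation of Lemma 2.2. We treat all $n\in(N/2,N]$ together. By the tail assumption and the Borel–Cantelli lemma, almost surely $X_1,\dots,X_N\in\mathcal X$ for all large $l$.

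Round $\sigma$ down to one of the $2l+1$ powers of two in $[N^{-2},1]$. This, and the replacement of $n$ by $N$ on the right of (1), changes only the constant $C$. Fix such a $\sigma$, and fix $q$ and $j$.

*Reduction to polynomial families.* Let $f=\sum_iw_ie^{Q_i}$ be as in the statement, labelled so that its first $j$ covariances are $\succeq L^{-2}I$. Lemma 2.2 provides sets $E_1,\dots,E_j\in\mathcal E(1/L)$ and $E_{j+1},\dots,E_q\in\mathcal E(\sigma)$. The number of possible lists $(E_1,\dots,E_q)$ is at most
$$
L^{Cq}\sigma^{-\kappa(q-j)}.\tag{2}
$$
Define
$$
\tilde f=\sum_{i=1}^qw_i\mathbf 1_{E_i}\sum_{k=0}^\Delta\frac{Q_i^k}{k!}+N^{-3}\mathbf 1_{\mathcal X}.
$$
Then $f\le\tilde f\le f+2N^{-3}$ on $\mathcal X$, and $\tilde f=0$ elsewhere. For large $N$ this gives $\int(\tilde f-f)_+\le N^{-2}$.

Adjoin to $\mathbb R^d$ a point $\dagger$ of unit measure, with $f_0(\dagger)=0$. Let $f^\dagger$ equal $\tilde f/(1+N^{-2})$ on $\mathbb R^d$, and put the remaining mass at $\dagger$. Then $f^\dagger$ is a probability density. By the Cauchy–Schwarz inequality,
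$$
\int\sqrt{f^\dagger f_0}\le\int\sqrt{ff_0}+\Big(\int(\tilde f-f)_+\Big)^{1/2}\le\int\sqrt{ff_0}+N^{-1}.
$$
Hence, when all observations lie in $\mathcal X$,
$$
R_n(f)\le R_n(f^\dagger)+1,\qquad Nh^2(f)\le Nh^2(f^\dagger)+1.\tag{3}
$$

For a fixed list, $f^\dagger$ is a polynomial of degree at most $\Delta+1$ in the weights and the coefficients of the quadratics $Q_i$. These are $p=(D+1)q$ variables. It lies in the span of $\mathbf 1_{\mathcal X}$, $\mathbf 1_{\{\dagger\}}$ and the functions $x^\alpha\mathbf 1_{E_i}$ with $|\alpha|\le2\Delta$. The list has at most $\min\{q,L^C\sigma^{-\kappa}\}$ distinct members. So these densities form a family of type $(p,\Delta+1,M)$ with
$$
\log M\le C\log(\min\{q,1/\sigma\}L).
$$

*Union bound.* Apply Lemma 2.1 to each list with
$$
t=\kappa(q-j)\log(1/\sigma)+C_1q\log(\min\{q,1/\sigma\}L).
$$
By (2), if $C_1=C_1(d,\varepsilon)$ is large enough, the exceptional events of all lists have total probability at most $L^{-4q}$. Summing over $j\le q$, over $q\ge1$ and over the $2l+1$ floors gives $O(L^{-3})=O(l^{-3})$. This is summable in $l$. The Borel–Cantelli lemma and (3) now yield (1). ∎

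### 5.2 Proofs of the results of Section 2

We need to know that a good fit spends $q_0$ of its components on non-degenerate Gaussians.

**Lemma 5.1.** *Let $f_0$ have order $q_0$, and fix $q\ge1$. There are $\delta>0$ and a compact set $\mathcal K$ of pairs $(\mu,\Sigma)$ with $\Sigma\succ0$ such that every $q$-component Gaussian mixture with $h(f)\le\delta$ has at least $q_0$ components in $\mathcal K$. In particular, if $q<q_0$, then $h(f)>\delta$ for all such mixtures.*

*Proof.* Otherwise there are $q$-component mixtures $f_m$ with $h(f_m)\to0$ and fewer than $q_0$ components in $\{|\mu|\le m,\ m^{-1}I\preceq\Sigma\preceq mI\}$. Pass to a subsequence along which the weights converge and each component $\phi_m$ behaves in one of the following ways:

- (a) its parameters converge, with a positive definite limit covariance;
- (b) its smallest eigenvalue $\lambda_m$ tends to zero;
- (c) its largest eigenvalue tends to infinity, or its covariance stays bounded and its mean tends to infinity.

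Fewer than $q_0$ components are of kind (a). In case (b), a slab of width $\lambda_m^{1/4}$ has $\phi_m$-mass tending to one and $f_0$-mass tending to zero. In case (c), every fixed ball has $\phi_m$-mass tending to zero. In both cases $\int\min(\phi_m,f_0)\to0$.

Let $f_\infty$ be the $L_1$ limit of the weighted sum of the components of kind (a). Since $\int\min(f_m,f_0)\to1$ and $\min(\cdot,f_0)$ is subadditive, we get $\int\min(f_\infty,f_0)=1$. As $\int f_\infty\le1$, this forces $f_\infty=f_0$, which contradicts the definition of $q_0$. ∎

For fixed $q$, the right side of (1) is $O(\log n)$. So almost surely, for every fixed $q$ and $\delta>0$,
$$
\sup\{R_n(f):\ f\in\mathcal F_q(\sigma_n),\ h(f)>\delta\}\le-\frac{n\delta^2}{20}+O(\log n).\tag{4}
$$

*Proof of Theorem 2.2.* For the upper bound, take $\delta$ and $\mathcal K$ from Lemma 5.1. By (4), only densities with $h(f)\le\delta$ matter. These have $q_0$ components in $\mathcal K$, so (1) applies with $j=q_0$ for large $n$.

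For the lower bound, let $\tau_n=(\log n)^{d/2+2}/n$, and choose $x_n$ with $f_0(x_n)=\tau_n/2$. Then $|x_n|\le C\sqrt{\log n}$. Since $|\nabla\log f_0(x)|\le C(1+|x|)$, we have $\tau_n/4\le f_0\le\tau_n$ on a ball $B_n$ around $x_n$ whose radius is a constant multiple of $(\log n)^{-1/2}$. The expected number of points among $X_1,\dots,X_n$ in $B_n$ is at least a constant times $(\log n)^2$. By Chernoff's bound and the Borel–Cantelli lemma, this number tends to infinity almost surely.

Let $s=q-q_0$, and choose $u\in\{1,\dots,d\}$ with $u(d+1-u)=\kappa$. Select $s$ disjoint groups of $u$ observations in $B_n$. Each group lies in an affine subspace of dimension $u-1$. Let $\phi_i$ be the Gaussian density centred at a point of group $i$, with variance $1$ along that subspace and variance $\sigma_n^2$ in the orthogonal directions. Then $\phi_i\ge C^{-1}\sigma_n^{-(d+1-u)}$ at all points of the group.

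The density $f=(1-s/n)f_0+n^{-1}\sum_i\phi_i$ belongs to $\mathcal F_q(\sigma_n)$, and
$$
R_n(f)\ge n\log(1-s/n)+su\log\frac{\sigma_n^{-(d+1-u)}}{Cn\tau_n}
=s\kappa\log\frac1{\sigma_n}-O(\log\log n).\qquad∎
$$

*Proof of Theorem 2.1.* We have $\hat\ell_{n,q_0}\ge\ell_n(f_0)$ and $\varpi_n=o(n)$. By Lemma 5.1 and (4), the order $q_0$ is eventually strictly preferred to every $q<q_0$. For consistency it remains to show that, eventually,
$$
\hat\ell_{n,q}-\ell_n(f_0)<(q-q_0)\varpi_n\qquad\text{for all }q_0<q\le q_n.\tag{5}
$$

*Part 1.* Take $\varepsilon=1/4$. For $q\le2q_0$, use Theorem 2.2. For $q>2q_0$, use (1) with $j=0$, together with $q\le2(q-q_0)$. In both cases the left side of (5) is at most
$$
(q-q_0)\{C'\log(1/\sigma_n)+O(\log\log n)\},
$$
uniformly in $q$, where $C'$ depends only on $d$. So (5) holds with $K_d=2C'$.

*Part 2.* Let $c<c_d$. Choose $\varepsilon\le1/4$ and an integer $q_1>q_0$ such that
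$$
(1+2\varepsilon)\,\kappa c\,\frac{q_1}{q_1-q_0}<\frac D2 .
$$
For $q\le q_1$, (5) follows from Theorem 2.2. For $q_1<q\le q_n$, inequality (1) with $j=0$ bounds the left side of (5) by $q\{(1+2\varepsilon)\kappa c+o(1)\}\log n$, uniformly in $q$, because $\log q_n=o(\log n)$. Since $q/(q-q_0)\le q_1/(q_1-q_0)$, (5) follows again.

If $c>c_d$, then Theorem 2.2, applied with $q_0$ and with $q_0+1$, gives
$$
\hat\ell_{n,q_0+1}-\hat\ell_{n,q_0}\ge\kappa c\log n-O(\log\log n)>\varpi_n
$$
for all large $n$. Hence $\hat q_n>q_0$. ∎

*Proof of Corollary 2.1.* Take $\varepsilon=1/4$ and $j=0$ in (1). Part 1 is immediate. In part 2, the right side of (1) is eventually at most $q\varpi_n$ for all $q$. Therefore $nh^2(\hat f)/20\le\hat q\varpi_n-R_n(\hat f)$, and the claim follows from the definition of $(\hat q,\hat f)$. ∎

### 5.3 Proof of Theorem 3.1

Write $\mathbb P_n$ for the empirical measure and $\mathbb G_n=\sqrt n(\mathbb P_n-P)$, where $P$ is the law of $X_1$.

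*Upper bound under (LOC).* Let $\mathcal M$ be the convex set of all mixtures $\int\phi_{\mu,I}\,dg(\mu)$, where $g$ is a probability measure on $\Theta$. For $f\in\mathcal M\setminus\{f_0\}$, put
$$
\chi_f=\|f/f_0-1\|_{L_2(P)},\qquad s_f=(f/f_0-1)/\chi_f .
$$
We use two cited results.

- Zhang and Volgushev (2026, proof of Theorem 2.1) show that $0<\chi_f<\infty$, and that $\mathcal S=\{s_f\}$ is $P$-Donsker with an envelope $S\in L_2(P)$.
- For a Donsker class with a square-integrable envelope, $\mathbb G_n/\sqrt{2\log\log n}$ is almost surely relatively compact in $\ell^\infty(\mathcal S)$. Its limit points are of the form $s\mapsto P(s\xi)$ with $P\xi=0$ and $P\xi^2\le1$ (Dudley and Philipp, 1983). Moreover $\sup_s|\mathbb P_ns^2-Ps^2|\to0$ almost surely (van der Vaart and Wellner, 1996, Lemma 2.10.14).

Since $Ps^2=1$ on $\mathcal S$, it follows that almost surely
$$
\limsup_{n\to\infty}\ \sup_{s\in\mathcal S}\frac{\mathbb G_n(s)^2}{2\log\log n}\le1.\tag{6}
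$$

Fix $\varepsilon\in(0,1/2)$, and choose $K$ with $PS^2\mathbf 1_{\{S>K\}}<\varepsilon/2$. Eventually $\mathbb P_ns^2\mathbf 1_{\{S\le K\}}\ge1-\varepsilon$ for all $s\in\mathcal S$. For $x>-1$,
$$
\log(1+x)\le x-\frac{x^2}{2(1+\varepsilon)^2}\mathbf 1_{\{|x|\le\varepsilon\}} .
$$
So for $\chi_f\le\varepsilon/K$,
$$
R_n(f)\le\sqrt n\,\chi_f\,\mathbb G_n(s_f)-\frac{1-\varepsilon}{2(1+\varepsilon)^2}\,n\chi_f^2
\le\frac{(1+\varepsilon)^2}{2(1-\varepsilon)}\sup_{s\in\mathcal S}\mathbb G_n(s)^2 .
$$
By (6), the middle expression is eventually negative for all $f$ with $\chi_f=\varepsilon/K$. The function $R_n$ is concave on the segment from $f_0$ to $f$ and vanishes at $f_0$. Hence $R_n(f)<0$ also when $\chi_f>\varepsilon/K$. Letting $\varepsilon\downarrow0$, we obtain
$$
\limsup_{n\to\infty}\ \sup_{f\in\mathcal M}\frac{R_n(f)}{\log\log n}\le1 .
$$
Since $\hat\ell_{n,q_0}\ge\ell_n(f_0)$, both limits superior in part 1 are at most one. In part 2, finiteness follows from Theorem 2.2.

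*Lower bound in both models.* Let $\vartheta\mapsto f_\vartheta$ be the $q_0$-component model near the interior point $\vartheta_0$, with score vector $\dot\ell$. Let $\phi$ be a Gaussian density in the model that has the covariance of the first true component and a mean different from all true means.

Distinct Gaussian densities are linearly independent over the polynomials, as one sees by comparing growth along a generic line. Hence the coordinates of $\dot\ell$ and the function $\phi/f_0-1$ are linearly independent in $L_2(P)$. We can therefore find $b_0>0$ and a vector $b$ such that
$$
e=b_0(\phi/f_0-1)+b^\top\dot\ell
$$
has unit norm and is orthogonal to $\dot\ell$. For small $t\ge0$, the density
$$
g_t=(1-b_0t)f_{\vartheta_0+tb}+b_0t\,\phi
$$
lies in the model with $q_0+1$ components, and the path $t\mapsto g_t$ has score $e$ at $t=0$.

Near $\vartheta_0$, the derivatives of $\log f_\vartheta$ up to order three are bounded by a polynomial in $|x|$. For any $\delta>0$ and all small $t$, those of $\log g_t$ are bounded by $Ce^{\delta|x|^2}$, by the choice of the covariance of $\phi$. Taylor's formula and the strong law of large numbers give, almost surely,
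$$
R_n(g_t)=\sqrt n\,t\,\mathbb G_n(e)-\tfrac12nt^2(1+o(1))\qquad(n\to\infty,\ t\downarrow0).\tag{7}
$$
They also give, for large $n$ and all $\vartheta$ in a fixed neighbourhood of $\vartheta_0$,
$$
R_n(f_\vartheta)\le\sqrt n\,(\vartheta-\vartheta_0)^\top\mathbb G_n(\dot\ell)-C^{-1}n|\vartheta-\vartheta_0|^2\le C|\mathbb G_n(\dot\ell)|^2 .
$$

By (4), Lemma 5.1 and the identifiability of finite Gaussian mixtures (Yakowitz and Spragins, 1968), every $q_0$-component mixture with $R_n\ge0$ eventually lies in this neighbourhood, up to relabelling. Thus
$$
\hat\ell_{n,q_0}-\ell_n(f_0)\le C|\mathbb G_n(\dot\ell)|^2 .
$$

By the multivariate law of the iterated logarithm, $(0,1)$ is almost surely a limit point of $(\mathbb G_n(\dot\ell),\mathbb G_n(e))/\sqrt{2\log\log n}$. Along the corresponding subsequence, take $t=\mathbb G_n(e)/\sqrt n$ in (7). This gives
$$
\hat\ell_{n,q_0+1}-\hat\ell_{n,q_0}\ge(1-o(1))\log\log n .
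$$

Underestimation is excluded by (4) and Lemma 5.1, as before. The statements about $\varpi_n=c\log\log n$ now follow from the two bounds. ∎

### 5.4 Proofs of the two key lemmas

*Proof of Lemma 2.1.* All densities below lie in one finite-dimensional subspace of $L_1(\nu)$, so a single null set suffices to make all linear identities hold pointwise. We use two standard facts.

- A nonnegative supermartingale started at one ever exceeds $e^t$ with probability at most $e^{-t}$ (Ville's inequality).
- For $s\ge p\ge2$, a list of $s$ polynomials of degree at most $\Delta$ on $\mathbb R^p$ takes at most $(50\Delta s/p)^p$ sign patterns in $\{-,0,+\}^s$ (Matoušek, 2002, Theorem 6.2.1). By padding the list, the bound $(50\Delta s)^p$ holds for all $s\ge1$.

Split $\mathcal F$ into the shells $\{Nh^2\le1\}$, for which we set $r=1$, and $\{r/2<Nh^2\le r\}$ for $r=2,4,\dots,2^{\lceil\log_2N\rceil}$. Fix one shell, and put $\gamma=\varepsilon/100$.

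*Step 1: normalized coordinates.* As $f$ ranges over the shell, the differences $f-f_0$ form a bounded set that spans a space of dimension $k\le M+1$. If $k=0$, there is nothing to prove. Otherwise choose $f_1,\dots,f_k$ in the shell so that $|\det(f_1-f_0,\dots,f_k-f_0)|$ is at least half its supremum. By Cramer's rule, every $f$ in the shell satisfies
$$
f-f_0=\sum_{a=1}^kc_a(f)\,(f_a-f_0),\qquad|c_a(f)|\le2 .
$$
The coordinate functionals extend linearly to the span of $f_0,\psi_1,\dots,\psi_M$. So each $c_a(f)$ is a polynomial in $\vartheta$ of degree at most $\Delta$.

Let $\eta=\gamma/(4k)$. Partition the shell into cells according to the signs of $c_a(f)-i\eta$, for $a\le k$ and all integers $i$ with $|i\eta|\le2$. There are at most $17k^2/\gamma$ such polynomials, so the number of cells is at most
$$
J=(850\,\Delta k^2/\gamma)^p .
$$
This bound does not depend on $r$. Within a cell, each coordinate varies by at most $\eta$.

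*Step 2: one density for each cell.* Put
$$
\check f_a=\frac{f_0+f_a}2,\qquad\bar f=f_0+\frac1{4k}\sum_{a=1}^k(f_a-f_0).
$$
In each cell fix a member $f'$, and let $f^*=(1-\gamma)f'+\gamma\bar f$. For any $f$ in that cell,
$$
f^*=(1-\gamma)f+\gamma g,\qquad
g=\bar f+\frac{1-\gamma}\gamma(f'-f)=f_0+\sum_ab_a(f_a-f_0),
$$
where $0\le b_a\le1/(2k)$ by the choice of $\eta$. Thus $g$ is a convex combination of $f_0,\check f_1,\dots,\check f_k$. Concavity of $R_n$ gives
$$
(1-\gamma)R_n(f)\le R_n(f^*)-\gamma\min\Big\{0,\ \min_aR_n(\check f_a)\Big\}.\tag{8}
$$

The function $h^2(\cdot,\cdot)$ is convex in each argument. So $Nh^2(\bar f)\le r$, and
$$
Nh^2(f^*,f')\le\gamma Nh^2(\bar f,f')\le4\gamma r\le r/100 .
$$
If $r\ge2$, the triangle inequality yields $\sqrt N\,h(f^*)\ge(2^{-1/2}-1/10)\sqrt r\ge\sqrt r/2$. In every shell, therefore,
$$
Nh^2(f^*)\ge(r-1)/4.\tag{9}
$$

*Step 3: two supermartingales.* First,
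$$
\mathbb E\,\frac{f_0}{\check f_a}(X_1)=1+\int\frac{(f_a-f_0)^2}{2(f_a+f_0)}\le1+2h^2(f_a)\le e^{2r/N}.
$$
So $\exp\{-R_n(\check f_a)-2nr/N\}$ is a supermartingale. Except with probability $e^{-t}$,
$$
R_n(\check f_a)\ge-(2r+t)\qquad\text{for all }n\le N.\tag{10}
$$
Second, by Hölder's inequality,
$$
\int(f^*)^{1-\varepsilon}f_0^{\varepsilon}\le\Big(\int\sqrt{f^*f_0}\Big)^{2\varepsilon}\le e^{-2\varepsilon h^2(f^*)}.
$$
So $\exp\{(1-\varepsilon)R_n(f^*)+2\varepsilon nh^2(f^*)\}$ is a supermartingale. By (9), except with probability $e^{-t}$,
$$
(1-\varepsilon)R_n(f^*)\le t-\varepsilon(r-1)/4\qquad\text{for all }n\ge N/2.\tag{11}
$$

*Step 4: conclusion.* Outside an event of probability at most $(J+k)e^{-t}$, (10) holds for all $a$ and (11) holds for all cells. Then (8) gives, for every $f$ in the shell and all $N/2\le n\le N$,
$$
(1-\varepsilon)(1-\gamma)R_n(f)\le(1+\gamma)t+\frac\varepsilon4-\Big(\frac14-\frac1{50}\Big)\varepsilon r .
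$$
For $\varepsilon\le1/4$ we have $1+\gamma\le(1+2\varepsilon)(1-\varepsilon)(1-\gamma)$. Hence
$$
R_n(f)\le(1+2\varepsilon)t+1-\varepsilon r/5 .
$$
Since $Nh^2(f)\le r$, this is the claimed inequality. A union bound over the at most $2+\log_2N$ shells completes the proof. ∎

*Proof of Lemma 2.2.* Write
$$
Q(x)=b-\tfrac12\rho(x)^2,\qquad\rho(x)=|\Sigma^{-1/2}(x-\mu)|,\qquad b\le d\log(1/\sigma)\le2dL .
$$
We include the empty set in $\mathcal E(\sigma)$. It serves whenever $e^Q\le N^{-3}$ on $\mathcal X$, so assume that this is not the case. Then $b>-3L$. Moreover, with $A=2(2d+3)L$,
$$
x\in\mathcal X\ \text{ and }\ e^{Q(x)}>N^{-3}\quad\Longrightarrow\quad\rho(x)^2\le A.\tag{12}
$$

Put $m=d+1$ and $y(x)=(x/L,1)\in\mathbb R^m$, so that $|y(x)|^2\le2$ on $\mathcal X$. Then $\rho(x)^2=y(x)^\top Gy(x)$, where $G=B^\top B$ and $B=\Sigma^{-1/2}(LI,\,-\mu)$. The function $\rho$ is $1/\sigma$-Lipschitz, and (12) applies to at least one point. So $|\Sigma^{-1/2}\mu|=\rho(0)\le\sqrt A+L/\sigma$. Consequently $G+I$ belongs to
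$$
\mathcal P=\{\Gamma:\ I\preceq\Gamma\preceq T^2I\},\qquad T=CL/\sigma .
$$

*A net of $\mathcal P$.* Call $\Gamma$ and $\Gamma'$ *close* if $\Gamma/4\preceq\Gamma'\preceq4\Gamma$. Let $\mathcal N\subset\mathcal P$ be a maximal set containing no two distinct close matrices. Every member of $\mathcal P$ is then close to a member of $\mathcal N$.

The sets $\{\Gamma':\Gamma/2\preceq\Gamma'\preceq2\Gamma\}$, for $\Gamma\in\mathcal N$, are disjoint and contained in $\{I/2\preceq\Gamma'\preceq2T^2I\}$. They all have the same positive mass under the measure $(\det\Gamma')^{-(m+1)/2}d\Gamma'$, because this measure is invariant under congruence.

Under this measure, the eigenvalues $\lambda_1>\dots>\lambda_m$ have density proportional to
$$
\prod_{i<j}\frac{\lambda_i-\lambda_j}{\sqrt{\lambda_i\lambda_j}}
$$
with respect to $\prod_id\lambda_i/\lambda_i$ (Muirhead, 1982, Theorem 3.2.17). Since $\kappa=\max_kk(m-k)$, this density is at most
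$$
\prod_{i<j}\Big(\frac{\lambda_i}{\lambda_j}\Big)^{1/2}
=\prod_{k=1}^{m-1}\Big(\frac{\lambda_k}{\lambda_{k+1}}\Big)^{k(m-k)/2}
\le\Big(\frac{\lambda_1}{\lambda_m}\Big)^{\kappa/2}\le(2T)^\kappa .
$$
Comparing masses gives $|\mathcal N|+1\le CT^\kappa(\log T)^m\le L^C\sigma^{-\kappa}$.

*The sets.* Let $\mathcal E(\sigma)$ consist of the empty set and the sets
$$
E_\Gamma=\{x\in\mathcal X:\ y(x)^\top\Gamma y(x)\le4(A+2)\},\qquad\Gamma\in\mathcal N .
$$
Choose $\Gamma\in\mathcal N$ close to $G+I$. By (12), $e^Q\le N^{-3}$ on $\mathcal X\setminus E_\Gamma$. On $E_\Gamma$ we have $\rho^2\le16(A+2)$, and hence $|Q|\le C_2L$ for some $C_2=C_2(d)$.

Finally, for $|z|\le C_2L$,
$$
\Big|e^z-\sum_{k=0}^\Delta\frac{z^k}{k!}\Big|\le e^{C_2L}\Big(\frac{eC_2L}{\Delta+1}\Big)^{\Delta+1}.
$$
The right side is at most $N^{-3}$ when $\Delta=\lceil CL\rceil$ with $C=C(d)$ large enough. ∎
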